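\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\on}{\operatorname}
\newcommand{\cA}{{\cal A}}\newcommand{\cB}{{\cal B}}\newcommand{\cC}{{\cal C}}
\newcommand{\cE}{{\cal E}}\newcommand{\cF}{{\cal F}}\newcommand{\cK}{{\cal K}}
\newcommand{\cL}{{\cal L}}\newcommand{\cM}{{\cal M}}\newcommand{\cO}{{\cal O}}
\newcommand{\cR}{{\cal R}}\newcommand{\cY}{{\cal Y}}\newcommand{\cZ}{{\cal Z}}
\renewcommand{\AA}{{\mathbb A}}\newcommand{\HH}{{\mathbb H}}
\newcommand{\ZZ}{{\mathbb Z}}\newcommand{\QQ}{{\mathbb Q}}\newcommand{\CC}{{\mathbb C}}
\newcommand{\FF}{{\mathbb F}}\newcommand{\Fq}{{\mathbb F}_q}
\newcommand{\Qlb}{\bar{\mathbb Q}_\ell}\newcommand{\gu}{\mathfrak u}
\newcommand{\Bun}{\on{Bun}}\newcommand{\IC}{\on{IC}}\newcommand{\Rep}{\on{Rep}}
\newcommand{\Four}{\on{Four}}\newcommand{\Eis}{\on{Eis}}\newcommand{\wt}{\on{wt}}
\newcommand{\SO}{\on{SO}}\newcommand{\SL}{\on{SL}}\newcommand{\GL}{\on{GL}}
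\newcommand{\RG}{\on{R\Gamma}}\newcommand{\D}{\on{D}}\newcommand{\HC}{\on{H}}
\newcommand{\He}{\on{H}^{\leftarrow}_G}\newcommand{\fm}{f_{\min}}
\newcommand{\iso}{\;\widetilde\to\;}
\newcommand{\<}{\langle}\renewcommand{\>}{\rangle}
\newcommand{\sect}[1]{\bigskip\centerline{\scshape #1}\nopagebreak}
\newcommand{\pt}[1]{\par\medskip\noindent #1\ }
\newtheorem{Lm}{Lemma}\newtheorem{Th}{Theorem}
\newtheorem{Pp}{Proposition}\newtheorem{Cor}{Corollary}
\theoremstyle{remark}\newtheorem{Rem}{Remark}
\theoremstyle{definition}\newtheorem{Def}{Definition}

\begin{document}
\title{Minimal automorphic sheaves in types $D$ and $E$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Let $X$ be a smooth projective curve over $\bar\FF_p$, and $G$ a simple group of type $D_n$ ($n\ge4$), $E_6$, $E_7$ or $E_8$. We construct a perverse sheaf $\cK_G$ on $\Bun_G$, irreducible on each component, whose trace of Frobenius is the minimal automorphic function up to a scalar and a locally constant function. It has the subregular Hecke property modulo constant complexes, and it lifts to a constructible complex having this property exactly. We compute the Fourier transform of $\cK_G$ along every abelian unipotent radical. For $\SO_{2n}$ we recover the sheaf of V.~Lafforgue and Lysenko. This proves their conjectures on its Hecke property, on its $Q$-model, and on the existence of its analogs for $E_6$ and $E_7$.
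\end{abstract}

\sect{1. Introduction}

\pt{1.1} Let $X$ be a smooth projective curve over a finite field and $G$ a split simple group of type $D$ or $E$. After the characters, the smallest automorphic representation of $G$ is the minimal one \cite{GRS,GS}. Its Arthur parameter is trivial on $\pi_1(X)$, and on $\SL_2$ it is the subregular homomorphism $\phi:\SL_2\to\check G$. Its spherical vector is a function $\fm$ on $\Bun_G(\Fq)$, and one would like to know the sheaf behind this function.

V.~Lafforgue and Lysenko \cite{LL} treated $G=\SO_{2n}$ in odd characteristic. By theta-lifting from $\SL_2$ they obtained an irreducible perverse sheaf on each component of $\Bun_G$. Their first theorem computes its restriction to the Siegel parabolic. The second gives the Hecke property at a fixed point of $X$, modulo local systems of finite order. They left open:
\begin{itemize}
\item the Hecke property over the whole curve, with a constant error term (Conjecture~1);
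\item the formula for the stabilizer $Q$ of an isotropic line (Conjecture~2);
\item the construction for $E_6$ and $E_7$ (Conjecture~4 and Section~9.2), and for $E_8$;
\item the existence of a complex $K_\phi$ having the Hecke property with no error term.
\end{itemize}
We solve these problems for all isogeny types and in all positive characteristics. The statements are in Section~2. Conjecture~1 needs one correction: the constant error term depends on the component of $\Bun_G$.

\pt{1.2} We do not use theta-lifting. A multiple of $\fm$ is a value of the normalized Borel Eisenstein series, and is therefore the trace of a \emph{virtual} sheaf $\Theta$. With Iwahori level at one point, $\Theta$ generates the reflection representation of the affine Hecke algebra. The main step is to pass from $\Theta$ to its irreducible constituents. The star operations of Kazhdan and Lusztig \cite{KL} are injective on irreducible perverse sheaves, so they cause no cancellation. Since the affine Dynkin diagram is a tree, each non-constant constituent of $\Theta$ generates the reflection representation modulo constant sheaves. This gives the Hecke property. A multiplicity one statement then shows that there is only one such constituent on each component, and estimates of weights determine its Fourier transform.

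\pt{1.3} The reflection representation is due to Lusztig \cite{Lu}. Our treatment of Eisenstein series follows Harder \cite{Ha}; compare \cite{KO}. Section~5 is a function field version of results known for number fields and $p$-adic fields: Fourier expansions of minimal forms \cite{GRS,MS,GGKPS}, multiplicity one \cite{KS}, and formulas for the spherical vector \cite{KP,SW}. We include proofs because we need all characteristics and uniformity in $q$.

Filtrations by nilpotent orbits on automorphic sheaves and functions are studied in \cite{Ly,GLR}, and the subregular step for ${\cal D}$-modules in \cite{Fa}. The geometric Langlands equivalence \cite{GR} gives access to ind-constructible eigen-objects from the spectral side. We know of no derivation of the theorems below from these works, and we do not use them.

We do not treat the Heisenberg model (\cite{LL}, Conjecture~3). As in Conjecture~1 of \cite{LL}, our Hecke isomorphisms are functorial in the representation, and no compatibility with tensor products is asserted.

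\sect{2. Main results}

\pt{2.1 {\scshape Notation}} Let $k=\bar\FF_p$, with $p$ any prime. (The construction in \cite{LL}, Section~7, also needs a finite field of definition.) Let $X$ be a smooth projective connected curve of genus $g$ over $k$, with canonical bundle $\Omega$. We use constructible $\Qlb$-sheaves, $\ell\ne p$, and omit Tate twists over $k$. Fix a nontrivial character $\psi$ of $\FF_p$.

Let $G$ be simple of type $D_n$ ($n\ge4$), $E_6$, $E_7$ or $E_8$, and $G^{sc}$ its simply-connected cover. Fix a Borel subgroup $B=TN$. Write $W$ for the Weyl group, $\Lambda$ for the coweight lattice and $U_\alpha$ for the root subgroups. We identify roots with coroots, so $\<\alpha,\alpha\>=2$. The symbols $\alpha_i,\varpi_i,\rho,s_i$ have their usual meaning. Let $I$ be the Dynkin diagram, numbered as in Bourbaki, and $\hat I=I\cup\{0\}$ the affine diagram. Both are trees, and $i\sim j$ means that $i,j$ are adjacent. Let $o\in I$ be the trivalent vertex and $r_i$ the distance from $i$ to $o$.

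The restriction of $\phi$ to the diagonal torus is the cocharacter $\sigma=2\rho-2\varpi_o$ of $\check T$. For $V\in\Rep(\check G)$ put $E_0(V)=\oplus_mV_m[m]$, where $V_m$ are the weight spaces of $\sigma$. Let $\He(V,\cdot):\D(\Bun_G)\to\D(X\times\Bun_G)$ be the Hecke functor, normalized as in \cite{LL}. The components of $\Bun_G$ are denoted $\Bun_G^\theta$, $\theta\in\pi_1(G)$.

\pt{2.2 {\scshape The Hecke property}} The function $\fm$ is defined in Section~3.3. It generates the minimal representation at every place.

\begin{Th}\label{T1}
There is a perverse sheaf $\cK_G$ on $\Bun_G$, irreducible and non-constant on each component, with the following properties.

1) For each $\theta$ there is a functor $E_1^\theta$ from $\Rep(\check G)$ to finite-dimensional graded vector spaces, and an isomorphism over $X\times\Bun_G^\theta$, functorial in $V$,
$$\He(V,\cK_G)\iso (E_0(V)\otimes\cK_G)[1]\oplus E_1^\theta(V).$$

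2) The sheaf $\cK_G$ has a Weil structure over some $\FF_{q_0}$ such that, for every power $q$ of $q_0$, its trace of Frobenius is the sum of a nonzero multiple of $\fm$ and a locally constant function.
\end{Th}

\begin{Th}\label{T2}
There is a distinguished triangle $L\to\cK_G\to K_\phi$ in $\D^+(\Bun_G)$, unique up to a unique isomorphism, such that the cohomology sheaves of $L$ are constant on each component and $\RG(\Bun_G,K_\phi)=0$. The constructible complex $K_\phi$ is nonzero on each component. There is an isomorphism over $X\times\Bun_G$, functorial in $V$,
$$\He(V,K_\phi)\iso (E_0(V)\otimes K_\phi)[1].$$
\end{Th}

\pt{2.3 {\scshape The $P$-model}} Let $P=MU\subset G$ be a maximal parabolic with abelian unipotent radical $U$. Let $Z\subset U^*$ be the $M$-orbit of highest weight vectors. For $\cF\in\Bun_M$ write $\gu=U_{\cF}$ for the associated vector bundle. Let $\cY_P$ classify $\cF\in\Bun_M$ with a map $y:\gu\to\Omega$. Let $\cZ_P\subset\cY_P$ be the locus where $y$ takes values in the twist of $Z\cup\{0\}$, and $\cZ_{P,0}$ its open part where $y$ vanishes nowhere. By $\IC(\cZ_P)$ we mean the intermediate extension of the shifted constant sheaf on the smooth stack $\cZ_{P,0}$.

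A left superscript $e$ denotes the open locus $\HC^0(X,\gu)=\HC^0(X,\gu\otimes\Omega)=0$. A right superscript $d\in\pi_1(M)$ denotes the preimage of a component of $\Bun_M$. The stacks ${}^e\cY_P$ and ${}^e\Bun_P$ are dual vector bundles over ${}^e\Bun_M$, and $\nu_P:{}^e\Bun_P\to\Bun_G$ is smooth.

\begin{Th}\label{T3}
Assume that $\deg\gu<0$ on $\Bun_M^d$. Then over ${}^e\Bun_P^d$ there is an isomorphism
$$\nu_P^*\cK_G[\on{dim.rel}(\nu_P)]\iso\Four_\psi\IC(\cZ_P).$$
\end{Th}

By Riemann--Roch, the slope of $\gu$ is at most $-|g-1|$ on ${}^e\Bun_M$. So the hypothesis is automatic for $g\ne1$. For $g=1$ it holds whenever ${}^e\cZ^d_{P,0}$ is nonempty. Thus Theorem~\ref{T3} contains Conjecture~4 of \cite{LL} in types $D$ and $E$.

\begin{Cor}\label{C}
For $H=\SO_{2n}$ and $p>2$, our $\cK_H$ is the sheaf constructed in \cite{LL}.
\end{Cor}

Hence Theorem~\ref{T1} proves Conjecture~1 of \cite{LL}, with $E_1$ depending on $\theta$. Theorem~\ref{T3} proves their Conjecture~2, with the above meaning of $\IC(\cZ_P)$ and with $\deg\gu<0$ if $g=1$.

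\begin{Rem}
The dependence on $\theta$ cannot be removed. Take $H=\SO_{2n}$, $g=0$ and $V$ standard. By (\cite{LL}, Proposition~4), $\cK_H$ is the $\IC$-sheaf of a proper closed substack of each component. All modifications of type $V$ of the trivial bundle lie outside its support, so $E_1^0(V)=0$. If also $E_1^1(V)=0$, then tensoring $\RG(\Bun_H,\cK_H)\ne0$ with $E_0(V)$ and with the shifted cohomology of the quadric of dimension $2n-2$ gives the same result. But these two complexes start in degrees $4-2n$ and $2-2n$.
\end{Rem}

\pt{2.4 {\scshape Traces and weights}} Choose a model of $X$ over $\FF_{q_0}$, and take $G$ split. The letter $q$ runs through the powers of $q_0$, and we enlarge $q_0$ when needed. By the Weil bounds we may assume that the points of $X(\Fq)$, even with one removed, generate $\on{Pic}X(\Fq)$. Write $F=\Fq(X)$, and $\AA\supset\cO$ for the adeles and the integral adeles. Fix $\Qlb\simeq\CC$. Let $v=-q^{1/2}$ be the trace of Frobenius on $\Qlb[-1](-\frac12)$. We also use $v$ as an indeterminate.

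A \emph{class} on a stack $S$ is a locally finite integral combination of irreducible pure perverse sheaves defined over $\FF_{q_0}$. It is determined by its trace functions for all $q$ (\cite{La}, Theorem~1.1.2). For $S$ smooth, its \emph{normalized trace} is $v^{\dim S}$ times its trace. Inverse images under smooth maps are shifted and twisted so as to preserve normalized traces. Like the Fourier transform, they preserve the weights of constituents.

A \emph{vertex} is an irreducible perverse sheaf over $k$ admitting a pure Weil structure. Let $\cM(S)$ be the module of locally finite $\ZZ[v^{\pm1}]$-combinations of vertices. Define a map $\wt$ from classes to $\cM(S)$ by sending a pure perverse sheaf of weight $w$ to $(-v)^w$ times the sum of its geometric constituents. It commutes with inverse images and with direct images with compact support. We use freely the decomposition theorem \cite{BBD,Su}.

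\begin{Lm}\label{Lw}
Let $A$ be a class on a stratified stack $S=\sqcup S_m$. Assume that the trace of $A$ at each point of $S_m(k)$ is $o(q^{-\dim S_m/2})$ as $q\to\infty$. Then all constituents of $A$ have negative weight.
\end{Lm}
\begin{proof}
We may assume $S$ of finite type. Let $w$ be the largest weight of a constituent. Among the supports of constituents of weight $w$ choose $Y$ of largest dimension. Over a dense open part of $Y$, lying in some $S_m$, the stalks of $A$ have weights $\le w-\dim Y$, and the part of weight $w-\dim Y$ is a nonzero virtual local system. Hence $w-\dim Y<-\dim S_m$, and $w<0$.
\end{proof}

\sect{3. The minimal automorphic function}

\pt{3.1} Let $\HH=\HH'\rtimes\pi_1(G)$ be the extended affine Hecke algebra. Here $\HH'$ is generated by $T_i$, $i\in\hat I$, with $(T_i+1)(T_i-v^2)=0$. Put
$$[2]=v+v^{-1},\qquad C_i=v^{-1}(T_i+1),\qquad D_i=[2]-C_i.$$
Specialized at $v^{\deg x}$, it is the Iwahori--Hecke algebra at a place $x$. The \emph{reflection module} $\cR$ has a basis $e_i$, $i\in\hat I$, with
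\begin{equation}\label{refl}
C_je_i=[2]e_i\ \ (j\ne i),\qquad C_ie_i=\sum_{j\sim i}e_j,\qquad \omega e_i=e_{\omega i}\ \ (\omega\in\pi_1(G)).
\end{equation}
The adjacency matrix of $\hat I$ has spectral radius $2$. So $\cR$ is irreducible over $\HH'$, both over $\QQ(v)$ and at every place. The vector $e_0$ is spherical. We use the following result of Lusztig (\cite{Lu}, see also \cite{GS}): \emph{the center of $\HH$ acts on $\cR$ by evaluation at $z_0=\sigma(v)\in\check T$.} The irreducible representation $\pi_x$ of $G(F_x)$ with Iwahori invariants $\cR$ is the minimal representation.

Call a module \emph{small} if it is killed by $D_iD_j$ for all distinct non-adjacent $i,j$, and by $D_iD_jD_i-D_i$ for all $i\sim j$. Call a function on $\Bun_G(\Fq)$ small if it generates a small module at every place.

\begin{Lm}\label{Ls}
A small $\HH$-module at a place $x$ is a direct sum of modules $\chi$ and $\cR\otimes\chi$, where $\chi$ runs through the characters of $\pi_1(G)$.
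\end{Lm}
\begin{proof}
In the small quotient of $\HH'$, any nonempty monomial in the $D_i$ is a multiple of the product along a geodesic of $\hat I$. So this quotient has dimension at most $1+|\hat I|^2$. The trivial module and $\cR$ are small, hence the quotient is $\CC\times\on{End}\cR$. Both modules extend to $\HH$.
\end{proof}

By \cite{Bo}, a small function generates under $G(F_x)$ a direct sum of characters and of twists $\pi_x\otimes\chi$.

\pt{3.2} Let $\zeta(t)=p_X(t)/(1-t)(1-qt)$ be the zeta function of $X$. Put
$$\xi(u)=u^{g-1}\zeta(u^{-1})=\xi(q/u),\qquad
\eta(u)=\Big(1-\frac uq\Big)\Big(1-\frac1{qu}\Big)\xi(qu)=(qu)^{g-1}p_X\Big(\frac1{qu}\Big)\frac{1-u/q}{1-u^{-1}}.$$
By Weil's theorem, the only zero of $\eta$ on $q^{\ZZ}$ is $u=q$, and its only pole is $u=1$. Both are simple. For $\cF\in\Bun_G(\Fq)$ and $z\in\check T$ set
$$E(\cF,z)=\sum_{\cF_B}v^{2\<\lambda,\rho\>}z^\lambda,\qquad
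\Xi(z)=\prod_{\alpha>0}\eta(z^\alpha),\qquad \Phi(\cF,z)=\Xi(z)E(\cF,z).$$
The sum is over the $B$-reductions of $\cF$, and $\lambda\in\Lambda$ is the degree of $\cF_B$.

We use the standard theory of Eisenstein series \cite{Ha,MW}. They are rational in $z$, and are holomorphic wherever their constant term along $B$ is. The intertwining operator for $w\in W$ acts on the spherical vector by $\prod_{\alpha>0,w\alpha<0}\xi(z^\alpha)/\xi(qz^\alpha)=\Xi(wz)/\Xi(z)$. So $\Phi$ is $W$-invariant, and its constant term on $\Bun_T^\lambda$ is
\begin{equation}\label{ct}
v^{2\<\lambda,\rho\>}\sum_{w\in W}\Xi(wz)(wz)^\lambda.
\end{equation}
Constant terms and Fourier coefficients are always averages.

\begin{Pp}\label{PE}
1) The function $\Phi(\cF,z)$ is a Laurent polynomial in $z$. There is a class $\Theta$ on $\Bun_G$ whose trace is $\Phi(\cdot,z_0)$ for every $q$.

2) At each place there is a map of $\HH$-modules from $\cR$ to functions, sending $e_0$ to $\Phi(\cdot,z_0)$.
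\end{Pp}
\begin{proof}
1) The only possible poles of (\ref{ct}) are simple poles along $z^\alpha=1$, and the residues of the terms $w$ and $ws_\alpha$ cancel. This gives the first claim. Expand $\Xi$ and $E$ as series in the $z^{-\alpha}$, $\alpha>0$. Each coefficient of $\Phi$ is then the trace of a class, built from symmetric powers of $X$ and the maps $\Bun_B^\lambda\to\Bun_G$. Over an open substack of finite type, the exponents $\lambda$ which occur are bounded above independently of $q$. By $W$-invariance they lie in a finite set independent of $q$. So we may substitute $z=\sigma(v)$.

2) Let $\varphi$ be a vector of the principal series which is Iwahori-invariant at $x$ and spherical elsewhere. The constant term of $\Xi(z)E(\varphi,z)$ is given by (\ref{ct}), with the term $w$ multiplied by $R_x(w,z)\varphi$. Here $R_x$ is the local intertwining operator, normalized to fix the spherical vector. Near $Wz_0$ its poles are simple and lie along $z^\alpha=q^{-1}$, for $\alpha>0$ with $w\alpha<0$. They are cancelled by the factors $\eta(z^{-\alpha})$ of $\Xi(wz)$. The poles along $z^\alpha=1$ cancel as before, because $R_x(s_\alpha,z)$ is the identity at the generic point of this divisor. So $\Xi(z)E(\varphi,z)$ is holomorphic on $Wz_0$.

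By Lusztig's result, $\cR$ embeds into the principal series at some point $wz_0$. Compose this embedding with the Eisenstein series. After scaling, $e_0$ goes to $\Phi(\cdot,wz_0)=\Phi(\cdot,z_0)$.
\end{proof}

\pt{3.3} Put $\chi_o=\rho-\varpi_o$. If $o,i_1,\dots,i_r=i$ is a geodesic of $I$, put $\chi_i=s_{i_r}\cdots s_{i_1}\chi_o$. Then
\begin{equation}\label{chi}
\rho-\chi_i=\varpi_o+\sum_{t=1}^rt\,\alpha_{i_t},
\end{equation}
and this equals $(r_i+1)\varpi_i$ if $i$ is an end vertex. Define
$$C=(1-q^{-1})^2\prod_{\alpha>0,\ \alpha\ne\alpha_o}\eta(q^{-\<\chi_o,\alpha\>})\ne0,\qquad \fm=v^{1-g}C^{-1}\Phi(\cdot,z_0).$$

Let $\psi_j$ be a character of $N(\AA)/N(F)$ which is nontrivial on $U_{\alpha_j}$ and trivial on the other root subgroups. Write $W_j(\varphi)$ for the $\psi_j$-coefficient of a function $\varphi$. For spherical $\varphi$ it is a function of a $T$-torsor $\cF_T$ and a nonzero rational map $y:\alpha_j(\cF_T)\to\Omega$. It vanishes unless $y$ is regular. In that case write $D$ for the divisor of $y$ and $\lambda$ for the degree of $\cF_T$.

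\begin{Pp}\label{PC}
1) The constant term of $\fm$ on $\Bun_T^\lambda$ is $\sum_{i\in I}a_iv^{2\<\lambda,\rho-\chi_i\>}$. Here $a_i=v^{1-g}\xi(q^{r_i+1})$ for $i\ne o$. The coefficient $a_o$ is an affine function of $\lambda$, whose coefficients are bounded by a power of $q$.

2) If $j$ is an end vertex of $I$ and $r=r_j$, then
\begin{equation}\label{Wj}
W_j(\fm)=v^{(2r+2)\<\lambda,\varpi_j\>-(2r+1)(g-1)}\sum_{0\le D'\le D}q^{r\deg D'}.
\end{equation}
\end{Pp}
\begin{proof}
1) The points of $Wz_0$ are $z=v^{-2\chi}$ with $\chi\in W\chi_o$. The stabilizer of $z$ is $\{1,s_\beta\}$, where $\beta$ is the unique positive root orthogonal to $\chi$. Let $S(\chi)$ be the set of $\alpha>0$ with $\<\chi,\alpha\>=-1$. Near $z$ we have
$$\Xi=\epsilon\cdot\prod_{\alpha\in S(\chi)}(1-z^\alpha/q)\big/(1-z^{-\beta}),$$
with $\epsilon$ holomorphic and invertible. Suppose $S(\chi)\ne\emptyset$, and let $h$ be holomorphic. The value of $(1+s_\beta)(\Xi h)$ at $z$ is $a(\chi)h(z)$. Here $a(\chi)=0$ if $|S(\chi)|\ge2$, and $a(\chi)=-\<\alpha,\beta\>\epsilon(z)$ if $S(\chi)=\{\alpha\}$.

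Every $\chi$ is reached from $\chi_o$ by simple reflections, each in a root having positive product with the current weight. Such a step adds an element to $S$ exactly when this product is $1$. The first step, say $s_i$, always does. After it $\<\alpha,\beta\>\ne0$ if and only if $i\sim o$, and later steps which add nothing to $S$ preserve $\<\alpha,\beta\>$. For $i\ne o$, the only simple root having product $\ge2$ with $\chi_i$ is the next one on the branch, if there is one. So $a(\chi)\ne0$ only for $\chi=\chi_i$.

The identity $\Xi(z)=\Xi(s_iz)\xi(qz^{\alpha_i})/\xi(z^{\alpha_i})$ gives $a(\chi_i)=C\xi(q^2)$ for $i\sim o$. It then gives $a(\chi_i)=C\xi(q^{r_i+1})$ by induction along each branch. Finally, $\chi_o$ contributes a first derivative. Now apply (\ref{ct}).

2) Put $u=z^{\alpha_j}$, and let $L_j$ be the Levi subgroup with the single simple root $\alpha_j$. Counting the line subsheaves in an extension of two line bundles shows that $\xi(qu)$ times the Eisenstein series of $L_j$ has Whittaker coefficient
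$$w(z)=v^{2\<\lambda,\rho\>}z^\lambda u^{1-g}\sum_{0\le D'\le D}u^{\deg D'}.$$
Taking first the constant term for $L_j$, we see that $W_j(\Phi)$ is the sum over $\{1,s_j\}\backslash W$ of the translates of the $s_j$-invariant function $\Xi(z)w(z)/\xi(qu)$.

Consider a point $v^{-2\chi}$. If $\<\chi,\alpha_j\>=0$, this function is holomorphic there. It vanishes, since $\chi\ne\chi_o$ and so $S(\chi)\ne\emptyset$. Otherwise we may assume $\<\chi,\alpha_j\><0$. Then $1/\xi(qu)$ is holomorphic, and the contribution is $a(\chi)w(z)/\xi(qu)$. It is nonzero only for $\chi=\chi_j$, where $u=q^r$ and it equals $Cw(z)$.
\end{proof}

Fix an end vertex and a pair $(\cF_T,y)$ with $D=0$, defined over $\FF_{q_0}$. We call it a \emph{base point}. Evaluating (\ref{Wj}) there, we see that $C$ is the trace of a class on a point, obtained from $\Theta$ by inverse and direct images. Since $\wt(p_X(q^m))=(1+v^{2m+1})^{2g}$, the Laurent polynomial $\wt(C)$ has leading coefficient $\pm1$. In particular $\wt(\Theta)\ne0$.

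\sect{4. The perverse sheaf $\cK_G$}

\pt{4.1} Fix $x\in X(k)$, which we may assume rational. Let $\cB$ classify $G$-torsors with a $B$-reduction at $x$. For $i\in\hat I$ let $p_i$ be the ${\mathbb P}^1$-bundle from $\cB$ to the stack of torsors with the $i$-th minimal parahoric structure at $x$. The algebra $\HH$ acts on classes on $\cB$ and on $\cM(\cB)$, with $C_i$ induced by $p_i^*p_{i*}[1](\frac12)$. The group $\pi_1(G)$ acts by automorphisms of $\cB$, simply transitively on its components.

For a vertex $K$ let $\tau(K)$ be the set of $i$ such that $K$ is not an inverse image under $p_i$. If $i\notin\tau(K)$, then $C_iK=[2]K$. If $i\in\tau(K)$, then $p_{i*}K$ is perverse and pure (\cite{BBD}, 4.2.6). So $C_iK$ is a sum, with coefficients in $\ZZ_{\ge0}$, of vertices $K'$ with $i\notin\tau(K')$. In particular, $C_iA=[2]A$ if and only if $i\notin\tau(K)$ for all vertices $K$ of $A$.

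The next lemma is the star operation of \cite{KL} in our setting.

\begin{Lm}\label{Lstar}
Let $i\sim j$, $i\in\tau(K)$ and $j\notin\tau(K)$. Exactly one vertex $K'$ of $C_iK$ has $j\in\tau(K')$, and its multiplicity is one. Denote it by $*_{ij}K$. Then $*_{ji}*_{ij}K=K$.
\end{Lm}
\begin{proof}
The element $c=C_jC_iC_j-C_j=C_iC_jC_i-C_i$ satisfies $C_ic=[2]c$, and $cK=[2](C_jC_iK-K)$. Hence
\begin{equation}\label{star}
C_jC_iK\equiv K\quad\text{modulo vertices with }i\notin\tau.
\end{equation}
A vertex $K'$ of $C_iK$ with $j\notin\tau(K')$ contributes nothing to (\ref{star}). Suppose $j\in\tau(K')$. By (\ref{star}) with $i$ and $j$ exchanged, $C_jK'$ contains a vertex with $i\in\tau$. All multiplicities are nonnegative, and the lemma follows.
\end{proof}

\pt{4.2} Say that a vertex $K$ on $\Bun_G$ has property (E) if $\He(V,K)$ is an inverse image from $\Bun_G$ for every $V$. For a vertex on $\cB$ we require the same over $X-x$. This property passes from $K$ to the vertices of $C_iK$.

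\begin{Lm}\label{LE}
1) The vertices of $\wt(\Theta)$ have property (E).

2) A vertex $K$ on $\cB$ with property (E) and $\tau(K)=\emptyset$ is the shifted constant sheaf on a component.
\end{Lm}
\begin{proof}
1) Assume first that the derived group is simply-connected. Let $\Eis^\lambda$ be the direct image of the $\IC$-sheaf of Drinfeld's compactification of $\Bun_B^\lambda$. We use two results of (\cite{BG}, Sections~2.1--2.2). First, $\He(V,\Eis^\lambda)$ is the inverse image of a shifted sum of complexes $\Eis^\mu$. Second, the generating series of the traces of the $\Eis^\lambda$ is $\prod_{\alpha>0}\zeta(q^{-1}z^{-\alpha})E(\cdot,z)$, up to a power of $v$. So $\Theta$ is a locally finite combination of the $\Eis^\lambda$. These are semisimple, and their summands have property (E).

In general, pass to a central extension of $G$ by a torus having simply-connected derived group. Each component of its stack of torsors maps smoothly, with connected fibres, onto a component of $\Bun_G$.

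2) The trace $f$ of $K$ is right invariant under all minimal parahoric subgroups at $x$, hence under $G^{sc}(F_x)$. By strong approximation \cite{Pr} it is invariant under $G^{sc}(\AA)$. So it is determined by its restriction to $\Bun_T(\Fq)$. The Hecke operator of highest weight $\lambda$ at a rational point $x'\ne x$ acts on $f$ as a nonzero scalar times translation by $\lambda\cdot x'$. By (E) this translate does not depend on $x'$. Since the points $x'$ generate the Picard group, $f$ depends only on the degree, and is constant on the component. This holds for all $q$.
\end{proof}

\begin{Pp}\label{PW}
The element $\wt(\Theta)$ has a non-constant vertex. Let $K_0$ be the inverse image to $\cB$ of any such vertex. There are vertices $K_i$, $i\in\hat I$, with $\tau(K_i)=\{i\}$ and
\begin{equation}\label{Ki}
C_iK_i=\sum_{j\sim i}K_j+(\text{a constant perverse sheaf}).
\end{equation}
\end{Pp}
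\begin{proof}
Let $\Theta_0\ne0$ be the inverse image of $\wt(\Theta)$. By Proposition~\ref{PE}, any element of $\HH$ which kills $e_0$ kills the traces of $\Theta$ for all $q$, hence kills $\Theta_0$. As $\cR$ is irreducible, we get an embedding $e_i\mapsto\Theta_i$ of $\cR\otimes\QQ(v)$ into $\cM(\cB)\otimes\QQ(v)$. By (\ref{refl}), all vertices of $\Theta_i$ have $\tau\subset\{i\}$. Let $S_i$ be the set of those with $\tau=\{i\}$. It is nonempty, since $C_ie_i\ne[2]e_i$. By Lemma~\ref{LE}, $S_0$ is the set of non-constant vertices of $\Theta_0$.

Let $j\sim i$. In the equality $C_i\Theta_i=\sum_{j'\sim i}\Theta_{j'}$ keep only the vertices with $j\in\tau$. Since $*_{ij}$ is injective there is no cancellation, and we find $*_{ij}S_i=S_j$. Define $K_i\in S_i$ by applying star operations to $K_0$ along the geodesic from $0$ to $i$. As $\hat I$ is a tree, $*_{ij}K_i=K_j$ for all $i\sim j$.

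Let $K'$ be a vertex of $C_iK_i$. If $j\ne i$ is not adjacent to $i$, then $C_j$ commutes with $C_i$, so $j\notin\tau(K')$. If $j\sim i$ and $j\in\tau(K')$, then $K'=K_j$. The remaining $K'$ have $\tau(K')=\emptyset$, and are constant by Lemma~\ref{LE}.
\end{proof}

\begin{Def}
Choose $K_0$ as above, and put $\cK_i=\oplus_{\omega\in\pi_1(G)}\,\omega K_{\omega^{-1}i}$. Since $\omega S_i=S_{\omega i}$, the summands of $\cK_0$ lie in $S_0$, one on each component. Let $\cK_G$ be the perverse sheaf on $\Bun_G$ whose inverse image is $\cK_0$.
\end{Def}

We will see in Section~5.4 that $\cK_G$ does not depend on the choices.

\pt{4.3 \emph{Proof of Theorem~\ref{T1}, 1).}} By (\ref{Ki}), the $\cK_i$ span a copy of $\cR$ in the quotient of $\cM(\cB)$ by the constant sheaves. On spherical vectors, the Hecke functor of $V$ at $x$ acts as the central element of $\HH$ attached to $V$. So it sends $\cK_G$ to $\on{tr}(\sigma(v),V)\cK_G$ modulo constant sheaves. The complex $\He(V,\cK_G)$ is pure, hence semisimple, and by Lemma~\ref{LE} it is an inverse image from $\Bun_G$. This gives the required isomorphism for irreducible $V$. As $\Rep(\check G)$ is semisimple, we extend it additively. \hfill$\square$

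\pt{4.4 \emph{Proof of Theorem~\ref{T2}.}} For $S=\Bun_G$ or $X\times\Bun_G$, let $\cL(S)\subset\D^+(S)$ consist of the complexes whose cohomology sheaves are successive extensions of constant sheaves on each component. Let $\cL^\perp(S)$ consist of those with $\RG(S,\cdot)=0$. A complex is the homotopy colimit of its truncations, so there are no nonzero maps from $\cL(S)$ to $\cL^\perp(S)$. Hence a triangle with first term in $\cL(S)$ and third term in $\cL^\perp(S)$ is determined by its middle term, up to a unique isomorphism.

We construct the triangle on one component. The cohomology of a perverse sheaf on it is bounded below and finite-dimensional in each degree. Indeed, in each degree it can be computed on an open substack of finite type whose complement has large codimension. Moreover $\HC^1(\Bun_G,\Qlb)=0$ by \cite{HS}, so extensions of constant sheaves on $\Bun_G$ are constant.

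Start with $K=\cK_G$. Let $m$ be the lowest degree with $\HC^m(K)\ne0$, and replace $K$ by the cone of $\HC^m(K)\otimes\Qlb[-m]\to K$. Since $\HC^1(\Qlb)=0$, the new complex has no cohomology in degrees $\le m$. Repeat. Each cohomology sheaf changes only finitely many times. So the homotopy colimit $K_\phi$ is constructible and bounded below, and gives the desired triangle. It is nonzero because $\cK_G$ is not constant.

Both projections of the Hecke stack to $X\times\Bun_G$ are proper on the support of the Satake kernel. They are locally trivial, with connected structure group. So the direct images of the kernel have constant cohomology sheaves. It follows that $\He(V,\cdot)$ sends $\cL$ to $\cL$. By the projection and K\"unneth formulas it also sends $\cL^\perp$ to $\cL^\perp$. Thus $\He(V,K_\phi)$ is the $\cL^\perp$-part of $\He(V,\cK_G)$. By Theorem~\ref{T1} this part is $(E_0(V)\otimes K_\phi)[1]$. \hfill$\square$

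\sect{5. Fourier coefficients and multiplicity one}

\pt{5.1} For a unipotent subgroup $V\subset G$ and a character $y$ of $V(\AA)$ trivial on $V(F)$, write $\varphi_{V,y}$ for the Fourier coefficient of $\varphi$. It is a function on $G(\AA)$. We identify the characters of $\AA/F$ with $F$, and write $y_\gamma\in F$ for the restriction of $y$ to $U_\gamma$.

Let $\alpha,\beta$ be orthogonal roots, and $\Sigma$ the set of roots $\gamma$ with $\<\gamma,\alpha+\beta\>=2$. It is a union of pairs $\{\gamma,\alpha+\beta-\gamma\}$. Its elements other than $\alpha,\beta$ have product $1$ with $\alpha$. It spans a root subsystem of type $D_m$, $m\ge4$, in which $\Sigma=\{\epsilon_1\pm\epsilon_i\}$. So $V_\Sigma=\prod_{\gamma\in\Sigma}U_\gamma$ is a vector group of dimension $2m-2$. Its characters carry the quadratic form $Q(y)=\sum\pm y_\gamma y_{\alpha+\beta-\gamma}$, the sum being over the pairs.

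\begin{Lm}\label{LQ}
If $\varphi$ is small and $Q(y)\ne0$, then $\varphi_{V_\Sigma,y}=0$.
\end{Lm}
\begin{proof}
Fix $h\in G(\AA)$. Choose a place $x$ with large residue field $\FF$, such that $h_x$ and $y$ are integral, $Q(y)$ is a unit, and the additive character has conductor $\cO_x$. Let $t$ be a uniformizer. The product of $(\alpha+\beta)/2$ with any root lies in $[-1,1]$. So there is a parahoric subgroup which contains $V_\Sigma(t^{-1}\cO_x)$ and shares an Iwahori subgroup with $G(\cO_x)$. Its reductive quotient has a factor of type $D_m$, in which $V_\Sigma(t^{-1}\cO_x)/V_\Sigma(\cO_x)$ is the unipotent radical of a parabolic.

By Lemma~\ref{Ls}, $\varphi$ generates under this finite group of type $D_m$ a sum of trivial and reflection representations. The latter has dimension $\sum_e|\FF|^e\le2|\FF|^{2m-3}$, where $e$ runs through the exponents \cite{CIK}. On the other hand, $Q\ne0$ is an open orbit of the Levi subgroup. So the reduction of $y$ has at least a constant times $|\FF|^{2m-2}$ rational conjugates. Hence it does not occur in these representations, and $\varphi_{V_\Sigma,y}(h)=0$.
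\end{proof}

\pt{5.2} Let $J$ be either $I$, or $I$ with an end vertex removed. Let $j\in J$ be an end vertex of $I$, and $i$ its neighbour. Let $LV$ be the standard parabolic whose Levi subgroup $L$ has the simple roots $J-\{j\}$. Let $\Psi$ be the set of roots of $J$ in which $\alpha_j$ has coefficient $1$. Assume that $\alpha_j$ has coefficient at most $1$ in all roots of $J$, or that $(J,j)=(E_8,8)$. Every $G$ has such a pair with $J=I$.

\begin{Pp}\label{PF}
Let $\varphi$ be small.

1) Let $y\ne0$ be a character of $V$ with $y_\gamma=0$ for $\gamma\notin\Psi$. Then $\varphi_{V,y}=0$ unless $y$ is conjugate to $\psi_j$ under $L(F)$. Moreover $\varphi_{V,\psi_j}=W_j(\varphi)$.

2) If $J=I$ and $W_j(\varphi)=0$, then $\varphi$ is invariant under $G^{sc}(\AA)$.
\end{Pp}
\begin{proof}
1) The Weyl group of $L$ is transitive on $\Psi$. So after conjugation we may assume that $y$ agrees with $\psi_j$ on $U_{\alpha_j}$. Conjugating by the groups $U_{\alpha_j-\gamma}(F)$, we may also assume $y_\gamma=0$ for all $\gamma\in\Psi$ with $\<\gamma,\alpha_j\>=1$.

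Let $\beta$ be orthogonal to $\alpha_j$, and either in $\Psi$ or a root of $L$. Form $\Sigma$ for $\alpha_j,\beta$. Each pair in $\Sigma$ other than $\{\alpha_j,\beta\}$ contains a root $\gamma$ of $V$ with $y_\gamma=0$. Indeed, if its members are not roots of $J$, one of them is positive. If they are roots of $J$, then $\alpha_j$ has a positive coefficient in one of them. Consider the group generated by these $U_\gamma$, by $U_{\alpha_j}$ and by $U_\beta$. Take a character of it which is trivial on the $U_\gamma$ and nontrivial on $U_{\alpha_j}$ and $U_\beta$. All its extensions to $V_\Sigma$ have $Q\ne0$. By Lemma~\ref{LQ} the corresponding coefficient of $\varphi$ vanishes. So does any coefficient obtained from it by integrating over a larger unipotent group.

Assume $\varphi_{V,y}\ne0$. We conclude that $y_\beta=0$ for all $\beta\in\Psi$ orthogonal to $\alpha_j$. This gives $y=\psi_j$, except for $E_8$, where $\Psi$ contains one root $\delta$ with $\<\delta,\alpha_8\>=-1$. If $y_\delta\ne0$, conjugation by $U_{\alpha_7}(F)$ keeps our normalization and makes $y_{\delta-\alpha_7}\ne0$. This is impossible, as $\delta-\alpha_7$ is orthogonal to $\alpha_8$.

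The same vanishing shows that $\varphi_{V,\psi_j}$ is left invariant under $U_\beta(\AA)$ for all roots $\beta$ of $J-\{i,j\}$. It is also left invariant under $(N\cap L)(F)$. Let $\delta$ be a positive root of $L$ involving $\alpha_i$. Since $i$ has a second neighbour in $J$, there is a root $\beta$ of $J-\{i,j\}$ with $\<\delta,\beta\>=1$. Then $U_\delta(\AA)$ consists of commutators of $U_\beta(\AA)$ with $U_{\delta-\beta}(F)$. So $\varphi_{V,\psi_j}$ is invariant under $(N\cap L)(\AA)$, and equals $W_j(\varphi)$.

2) By 1), the constant terms of $\varphi$ along $V$ and along $[V,V]$ coincide. If $V$ is abelian, $\varphi$ is thus invariant under a root subgroup. For $E_8$ we have $[V,V]=U_{\tilde\alpha}$, with $\tilde\alpha$ the highest root. Choose $\gamma\in\Psi$. The coefficients of $\varphi$ along $U_{\tilde\alpha}U_\gamma$ vanish for the nontrivial characters which are trivial on $U_{\tilde\alpha}$. The group $\SL_2(F)$ of the root $\tilde\alpha-\gamma$ is transitive on all nontrivial characters. So again $\varphi$ is invariant under a root subgroup. Conjugating by $G(F)$, we get all root subgroups.
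\end{proof}

\pt{5.3} We can now prove multiplicity one.

\begin{Pp}\label{PM}
Let $\varphi$ be small. Assume that it is a Hecke eigenfunction with parameter $z_0$ at each point of $X(\Fq)$. Then $\varphi$ is a multiple of $\fm$.
\end{Pp}
\begin{proof}
Take $J=I$ and $j$ as in Section~5.2. The group $L_j$ is the product of $\GL_2$ and a torus, and its center is the torus $T_j=\ker\alpha_j$.

The space of $(N(F_x),\psi_j)$-equivariant functionals on $\pi_x$ has dimension one. Indeed, they factor through the Jacquet module for $L_j$. Its Iwahori invariants are $\cR$, with the same action of $D_j$ \cite{Bo}. A composition factor is generic if and only if $D_j$ is nonzero on its invariants. As $D_j$ has rank one on $\cR$, there is exactly one generic factor.

By Proposition~\ref{PE}, the resulting spherical Whittaker function is the local factor $w_x$ of (\ref{Wj}). View $W_j(\varphi)$ as a function on $T(\AA)$. By Lemma~\ref{Ls}, as a function of the $x$-component it is a combination of the functions $\chi w_x$. If $x$ is rational, the eigenvalue allows only $\chi=1$. So $W_j(\varphi)$ and $W_j(\fm)$ transform by the same character under $T_j(F_x)$ for all rational $x$. These points generate the Picard group, so the same holds for $T_j(\AA)$. The cocharacters of $T_j$ surject onto $\pi_1(G)$. Hence only $\chi=1$ occurs at every place, and $W_j(\varphi)=\gamma W_j(\fm)$ for some $\gamma\in\CC$.

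By Proposition~\ref{PF}, $\varphi-\gamma\fm$ is invariant under $G^{sc}(\AA)$. Having Hecke parameter $z_0$, it is zero.
\end{proof}

\pt{5.4 \emph{Proof of Theorem~\ref{T1}, 2).}} Choose a Weil structure of weight $0$ on $K_0$. The star operations transport it to the $K_i$. The congruence (\ref{star}) holds for classes, so (\ref{Ki}) holds for classes too. Let $f_i$ be the normalized trace of $\cK_i$, so that $f=f_0$ is that of $\cK_G$. Then $C_if_i=\sum_{j\sim i}f_j+m_i$, where $m_i$ is locally constant and bounded independently of $q$.

The system $[2]c_i-\sum_{j\sim i}c_j=m_i$ has a unique locally constant solution, and $c_i=O(q^{-1/2})$. The functions $f_i-c_i$ satisfy (\ref{refl}). So $f-c_0$ is a Hecke eigenfunction with parameter $z_0$ at $x$. By (E), the same holds at all rational points.

Let us check that $f$ is small. Take a place with geometric points $x_1,\dots,x_m$. The image of $f$ under a monomial in the $C_i$ at this place is the trace of the complex obtained from $\cK_G$ by applying that monomial at each $x_a$. Proposition~\ref{PW} applies at each $x_a$, and operations at different points commute. So each geometric constituent of this complex has $|\tau|\le1$ at each $x_a$. Only constituents fixed by Frobenius contribute to the trace, and for them $\tau$ is the same at all $x_a$. Hence the $\HH$-module generated by $f$ is spanned by functions killed by all the $D_i$ but one. Such functions are killed by $D_iD_j=D_jD_i$ and by $D_iD_jD_i-D_i=D_jD_iD_j-D_j$, in the non-adjacent and adjacent cases respectively.

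Proposition~\ref{PM} now gives
\begin{equation}\label{tr}
f=\gamma\fm+c_0,\qquad c_0=O(q^{-1/2}).
\end{equation}
Evaluating $W_j$ at a base point, we see that $\gamma$ is the trace of a class $\Gamma$ on a point. So the classes $C\cdot\cK_G$ and $\Gamma\cdot\Theta$ agree, up to a power of $v$ and modulo constant sheaves. Comparing their $\cK_G$-isotypic parts shows that \emph{$\Gamma$ divides $C$} in the ring of classes on a point. In particular $\gamma\ne0$ for all $q$. Applying $\wt$, we also see that the components of $\cK_G$ are the only non-constant vertices of $\wt(\Theta)$. \hfill$\square$

\sect{6. The $P$-model}

\pt{6.1} We need two preliminaries. Let $H$ be a split reductive group with simple derived group and Lie algebra $\mathfrak h$. Let $P'=M'U'\subset H$ be a maximal parabolic with $U'$ abelian. We use the notation of Section~2.3 for it.

\begin{Lm}\label{LA}
1) Each $\cF\in\Bun_H(\Fq)$ lifts to ${}^e\Bun_{P'}(\Fq)$. One may require $\deg\gu'$ to be arbitrarily negative, and the reduction to lie in a given nonempty open subset of $(H/P')(F_x)$ at one place $x$.

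2) Let $\varphi$ be a function on $\Bun_H(\Fq)$ whose inverse image is constant on the fibres of ${}^e\Bun_{P'}\to\Bun_{M'}$. Then $\varphi$ is invariant under $H^{sc}(\AA)$.
\end{Lm}
\begin{proof}
1) Let $\cA$ be a line bundle of large degree. The bundles $\mathfrak h_\cF$, $\mathfrak h_\cF\otimes\Omega$ and $\mathfrak h_\cF\otimes\cA$ have finitely many nonzero sections over $\Fq$. Attach to each of them its own place, different from $x$. At that place, the condition that the section does not lie in $\gu'$ is open and nonempty. Apply weak approximation to $H/P'$.

2) Let $h\in H(\AA)$ and $u\in U'(F_x)$. By 1), after left multiplication by $H(F)$ we may assume that $h$ defines a point of ${}^e\Bun_{P'}$, and that $h_x\in P'(F_x)\kappa$ with $\kappa$ so close to $1$ that $\kappa$ and $u^{-1}\kappa u$ are integral. Then $hu\in U'(F_x)hH(\cO)$, so $\varphi(hu)=\varphi(h)$. The $H(\cO_x)$-conjugates of $U'(F_x)$ generate the image of $H^{sc}(F_x)$.
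\end{proof}

Now let $H$ have simply-laced diagram $J$, and let $P'$ correspond to $j\in J$. The complement of the zero section in $\cZ_{P'}$ is stratified by the degree $m$ of the divisor $D$ of $y$. The strata $\cZ_{P',m}$ are smooth, since a point is a reduction to the stabilizer of a line in $Z$, a divisor $D$, and a trivialization of one line bundle. Refine this reduction to a Borel subgroup and let $\lambda$ be its degree. Then $\<\lambda,\alpha_j\>=2g-2-m$.

The tangent space to $Z$ corresponds to the positive roots $\beta$ of $J$ with $\<\beta,\alpha_j\>\ge1$. There are $2s+2b+1$ of them, and their sum is $(2s+2)\varpi_j^J+b\alpha_j$. Here $\varpi_j^J$ is the fundamental weight in the span of $J$, and $s,b$ are as follows.
$$\begin{array}{c|ccccc}
(J,j)&(A_{n-1},\text{end})&(D_n,1)&(D_n,n)&(E_6,1)&(E_7,7)\\ \hline
s&(n-2)/2&n-3&1&2&3\\
b&0&1&n-3&3&5
\end{array}$$
In types $D$ and $E$ one has $s=r_j$. By Riemann--Roch, $\dim\cZ_{P',m}-\dim\Bun_{M'}$ equals $m+\sum_\beta(g-1-m-\<\lambda,\beta\>)$. That is,
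\begin{equation}\label{dim}
\dim\cZ_{P',m}=\dim\Bun_{M'}+(2s+1)(g-1)-(2s+2)\<\lambda,\varpi_j^J\>-(2s+b)m.
\end{equation}

\pt{6.2 {\scshape Outside the zero section}} We begin the proof of Theorem~\ref{T3}. Let $j$ be the vertex of $P$ and $r=r_j$. Let $\cA$ be the inverse Fourier transform of the inverse image of $\cK_G$. It is a pure perverse sheaf of weight $0$ on ${}^e\cY_P$. Its trace is $v^{-\dim\Bun_M}$ times the Fourier coefficient of $f$.

By (\ref{tr}), Proposition~\ref{PF}, (\ref{Wj}) and (\ref{dim}), this trace vanishes outside $\cZ_P$. On $\cZ_{P,m}$ it equals
$$\gamma\,v^{-\dim\cZ_{P,m}-(2r+b)m}\sum_{0\le D'\le D}q^{r\deg D'}.$$
In particular, on ${}^e\cZ_{P,0}$ the class of $\cA$ is $\Gamma$ times the shifted constant sheaf.

The stack ${}^e\cZ_{P,0}$ is nonempty. To see this, take $\cF$ induced from the center of $M$ with $\gu$ very negative, and define $y$ by two sections without common zeros and a plane contained in $Z\cup\{0\}$. So $\Gamma$ is an actual Frobenius module, pure of weight $0$, and $\wt(\Gamma)=\dim\Gamma$. This integer divides $\wt(C)$, whose leading coefficient is $\pm1$. Hence $\dim\Gamma=1$. Twisting the Weil structure, we assume from now on that $\gamma=1$.

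For $m>0$ the trace of $\cA$ on $\cZ_{P,m}$ is $O(|v|^{-\dim\cZ_{P,m}-bm})$, and $b>0$. Refine the strata so that $\IC(\cZ_P)$ is smooth along them. Lemma~\ref{Lw} shows that, outside the zero section, $\cA-\IC(\cZ_P)$ has negative weights. Being pure of weight $0$, it vanishes there. So, over $k$,
$$\cA\iso\IC(\cZ_P)\oplus\cA_0,$$
with $\cA_0$ supported on the zero section. The $*$-restriction of $\IC(\cZ_P)$ to the zero section has negative perverse degrees, hence constituents of negative weight. The normalized trace of the $*$-restriction of $\cA$ is the constant term $f_P$ of $f$ along $P$. It remains to prove that \emph{the class with normalized trace $f_P$ has negative weights on ${}^e\Bun_M^d$.}

\pt{6.3 {\scshape The zero section}} We may assume ${}^e\Bun_M^d$ nonempty. Fix $\lambda^0\in\Lambda$ over $d$ and put $a=\<\lambda^0,\varpi_j\>$. The sum of the roots of $U$ is $h\varpi_j$, where $h=2r+2b+2\le\dim U$. So $a$ is at most the slope of $\gu$, whence
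\begin{equation}\label{a}
a<0,\qquad a\le1-g.
\end{equation}
Up to a diagram automorphism, $(I,j)$ is $(D_n,1)$, $(D_n,n)$ with $n\ge5$, $(E_6,1)$ or $(E_7,7)$. Let $j'$ be $n$, $n-1$, $6$ or $1$ respectively. Put $J=I-\{j\}$, and let $P'=M'U'\subset M$ be the parabolic of $j'$. Its unipotent radical is abelian.

We will find a class $\cC$ on $\Bun_M^d$ whose normalized trace $f'$ has the following properties.
\begin{itemize}
\item[(a)] $f'=f_P$ on ${}^e\Bun_M^d$.
\item[(b)] The inverse Fourier transform of the inverse image of $\cC$ to ${}^e\Bun_{P'}$ has negative weights outside the zero section.
\item[(c)] For $\lambda=\lambda^0-2t\rho_M$ with $t$ a large integer, the constant term of $f'$ along $B\cap M$ on $\Bun_T^\lambda$ tends to $0$ as $q\to\infty$.
\end{itemize}

This suffices. Indeed, write $\cC=\cC_{\ge0}+\cC_{<0}$ according to weights. By (b) and Lemma~\ref{LA}, the trace of $\cC_{\ge0}$ is invariant under $M^{sc}(\AA)$. For $t$ large both maps in
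$$\Bun_M^d\gets\Bun_{B\cap M}^\lambda\to\Bun_T^\lambda$$
are smooth, and the fibres of the second are affine spaces. So taking the constant term does not increase the weights of constituents. By (c) and Lemma~\ref{Lw}, the constant term of $\cC$ has negative weights. Hence so does that of $\cC_{\ge0}$.

By invariance, the inverse image of $\cC_{\ge0}$ to $\Bun_{B\cap M}^\lambda$ equals the inverse image of its constant term. Its weights are thus both negative and nonnegative, so it is zero. By invariance again, the trace of $\cC_{\ge0}$ vanishes on all of $\Bun_M^d$. Now apply (a).

\pt{6.4} We first show that $f_P$ satisfies (c). Use (\ref{tr}) and Proposition~\ref{PC}. The term $c_0$ tends to $0$. The term $i=j$ is $O(|v|^{(2r+2)a+(2r+1)(g-1)})$, and this exponent is negative by (\ref{a}). For $i\ne j$, (\ref{chi}) gives $\<\rho_M,\rho-\chi_i\>>0$. So the other terms tend to $0$ once $t$ is large.

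Next apply Proposition~\ref{PF} to $(J,j')$, and put $r'=r_{j'}$. The nonzero Fourier coefficients of $f_P$ along $U'$ are supported on $\cZ_{P'}$, where they are given by (\ref{Wj}) for $j'$.

Suppose that $(I,j)\ne(D_n,n)$, and take $f'=f_P$. The table shows that $s=r'$ for $(J,j')$. By (\ref{Wj}) and (\ref{dim}), the trace of the Fourier transform on $\cZ_{P',m}$ is $O(|v|^{-\dim\cZ_{P',m}+\epsilon})$, where
$$\epsilon=(2r'+2)\<\lambda,\varpi_{j'}-\varpi^J_{j'}\>-bm.$$
Since $\varpi_{j'}-\varpi_{j'}^J$ is a positive multiple of $\varpi_j$ and $a<0$, we get $\epsilon<0$. Lemma~\ref{Lw} gives (b).

\pt{6.5 {\scshape The Siegel parabolic}} Let $(I,j)=(D_n,n)$ with $n\ge5$. An $M$-torsor gives a rank $n$ bundle $\cE$, defined up to a twist, and $\gu$ is $\wedge^2\cE$ tensored with a line bundle. We measure degrees after the formal twist of $\cE$ by a square root of that line bundle. Then $\lambda=(\lambda_1,\dots,\lambda_n)$ and $\deg\cE=2a$. Let $S_l$ be the number of invertible subsheaves of $\cE$ of degree $l$. It is the trace of a class. Put
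$$l^*=l+g-1,\qquad \beta_l=v^{(2n-4)l^*-(g-1)}.$$
Call $l$ \emph{bad} if $2a+(n-4)l^*\ge0$. In that case $l^*>0$. Define
$$f'=f_P-\sum_{l\text{ bad}}\beta_lS_l.$$
The sum is locally finite.

(a) Suppose that $\cE$ lies in ${}^e\Bun_M^d$ and has a line subbundle $L$ of degree $\ge l$. The slope of $L\otimes(\cE/L)\subset\gu$ is at most $-|g-1|$. So $(n-2)l+2a\le-(n-1)|g-1|$, whence $(n-2)l^*\le-2a$. Thus $l$ is not bad.

(b) A $P'$-torsor is an extension $0\to\cE_{n-1}\to\cE\to L_n\to0$. Count the liftings to $\cE$ of the subsheaves $L_n(-D')$. We find that the Fourier coefficient of $S_l$ at $y\ne0$ is the sum, over $D'\le D$ of degree $\lambda_n-l$, of
$$q^{\chi(L_n^{-1}(D')\otimes\cE_{n-1})}=q^{2a-\lambda_n-(n-1)l^*}.$$
Since $\<\lambda,\varpi_{n-1}\>=a-\lambda_n$, the coefficient of $\beta_lS_l$ is exactly the part of (\ref{Wj}) with $\deg D'=\lambda_n-l$.

So the coefficient of $f'$ is (\ref{Wj}), summed only over those $D'$ for which $\lambda_n-\deg D'$ is not bad. On $\cZ_{P',m}$ put $l=\lambda_n-m$. If $l$ is bad, the sum is empty. Otherwise the largest term is $D'=D$. By (\ref{dim}), the trace of the Fourier transform is then $O(|v|^{-\dim\cZ_{P',m}+2a+(n-4)l^*})$. Apply Lemma~\ref{Lw}.

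(c) Sort the subsheaves by the first step of the flag which contains them. The constant term of $\beta_lS_l$ is then a sum over those $1\le i\le n$ with $l\le\lambda_i$. The $i$-th term is $O(|v|^{\epsilon_i})$, where
$$\epsilon_i=2(n-2-i)l^*+(g-1)+2(\lambda_1+\dots+\lambda_i).$$
For bad $l$ we have $\epsilon_n=-4l^*+(g-1)+4a<0$, by (\ref{a}). For $i<n$ we have $\lambda_1+\dots+\lambda_i=-ti(n-i)+O(1)$ and $0<l^*\le ti+O(1)$. So $\epsilon_i\le-2ti+O(1)$, which is negative for $t$ large. Together with Section~6.4 this gives (c). Theorem~\ref{T3} is proved. \hfill$\square$

\pt{6.6 \emph{Proof of Corollary~\ref{C}.}} Work on one component of $\Bun_H$, and let $P$ be the Siegel parabolic. The sheaf of \cite{LL} is irreducible and has a Weil structure (\emph{loc.\ cit.}, Section~7.1). Both sheaves are defined over a finite extension $E$ of $\QQ_\ell$.

By Theorem~\ref{T3} and (\cite{LL}, Theorem~1), for all sufficiently negative $d$ of the appropriate parity their inverse images to ${}^e\Bun_P^d$ are geometrically irreducible and isomorphic. So the two Weil structures differ there by a scalar $c_d\in E^*$. The images of any two of these stacks meet at a point of the support where the stalks are nonzero. Comparing determinants of Frobenius at such a point, we see that $c_d/c_{d'}$ is a root of unity.

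The field $E$ has finitely many roots of unity. So after enlarging $q_0$ all the $c_d$ are equal, and after a twist they are $1$. By Lemma~\ref{LA}, every rational point lifts to one of these stacks. Hence the two sheaves have the same traces for all $q$, and are isomorphic. \hfill$\square$

\end{document}
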